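\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalheight=24 true cm,totalwidth=15 true cm]{geometry}

\title{Hilbert irreducibility and dense subgroups of algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{ex}[theo]{Example}

\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Din}{\Delta^{\mathrm{in}}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\Gal}{\operatorname{Gal}}
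\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\maketitle

\begin{abstract}
We prove Hilbert's irreducibility theorem for every connected algebraic group over a finitely generated field of characteristic zero: given finitely many ramified covers, every finitely generated Zariski dense group of rational points contains a coset of finite index none of whose points lifts. This was known for linear groups and for abelian varieties. The new cases include non-split semiabelian varieties and vector extensions of abelian varieties.

It follows that the integral points of a group scheme have the weak Hilbert property as soon as they are dense. This settles a question left open by Luger.
\end{abstract}

\section{Introduction}

Let $k$ be a finitely generated field of characteristic zero, $G$ a connected algebraic group over $k$ and $\Gamma\subset G(k)$ a finitely generated, Zariski dense subgroup. A \emph{cover} of $G$ is a finite surjective morphism $Y\to G$ with $Y$ normal and integral. It is \emph{ramified} if it is not \'etale. For finitely many covers $\pi_i\colon Y_i\to G$, Hilbert's irreducibility theorem leads to two problems.

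\bigskip

\noindent{\bf Problem WH:}
Assume that every $\pi_i$ is ramified. Does $\Gamma$ contain a coset of a subgroup of finite index which is disjoint from all the sets $\pi_i(Y_i(k))$?

\bigskip

\noindent{\bf Problem HI:}
Assume that no $\pi_i$ factors through an \'etale cover of degree greater than one. Does $\Gamma$ contain such a coset over which all fibres of all the $\pi_i$ are integral?

\bigskip

Some assumption on the ramification is necessary, because all of $\Gamma$ lifts along an isogeny after a finite extension of $k$. Problem WH is a sharp form, for algebraic groups, of the weak Hilbert property of Corvaja and Zannier \cite{CZ}.

For $G=\Ga$ one recovers Hilbert's theorem, and $\Gm$ was treated by D\`ebes \cite{De}. The case of tori is closely tied to linear recurrences and to Pisot's $d$-th root conjecture, see \cite{Za00,FZ,Za10}. For linear groups the answers are affirmative by the work of Corvaja \cite{Co} and Liu \cite{Liu}. Zannier \cite{Za10} handled cyclic subgroups of powers of an elliptic curve without complex multiplication, and Corvaja, Demeio, Javanpeykar, Lombardo and Zannier \cite{CDJLZ} solved both problems for abelian varieties.

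Luger \cite{Lu} combined the linear and the abelian case. He showed that a connected group scheme $\mathcal G$ over a normal finitely generated domain $R$, with dense rational points, has the weak Hilbert property over some localization of $R$. He pointed out that it is unknown whether the localization can be avoided when $\mathcal G(R)$ is already dense. The difficulty is that a dense subgroup may meet every coset of the linear part of $G$ at most once (Example \ref{ex}), so that one cannot argue fibre by fibre.

Here we solve Problems WH and HI affirmatively for every $G$ and every $\Gamma$ (Theorem \ref{main} and Corollary \ref{problems}), and we answer Luger's question (Corollary \ref{integral}).

The proof reduces to a cyclic group $\Gamma=\Z P$. It then follows the strategy of \cite{Za10} and \cite{CDJLZ}: find a torsion point that does not lift, and a prime modulo which it is a multiple of $P$. Two obstacles arise that are absent for linear groups and abelian varieties. On a non-split semiabelian variety Kummer theory can fail, as Jacquinot and Ribet \cite{JR} discovered. We show in Section \ref{sec:tori} that the reductions of $\Z P$ nevertheless reach enough torsion points of some subtorus. On a vector extension of an abelian variety, the torsion points of order prime to $p$ reduce modulo $p$ into an abelian subvariety whose degree may grow with $p$. We show in Section \ref{sec:vector} that for infinitely many $p$ the relevant covers stay irreducible over this subvariety.

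\section{Covers of algebraic groups and preliminaries}\label{sec:prelim}

Density always refers to the Zariski topology. A \emph{coset of finite index} is a coset of a subgroup of finite index, and a \emph{progression} is a coset of finite index in $\Z$. Since $G$ is connected, every coset of finite index in $\Gamma$ is dense. When proving that points do not lift we may enlarge the ground field. We may also assume that the covers are geometrically integral, since otherwise they have no rational points.

Let $W\to G$ be a Galois cover with group $\Delta$. A point $x\in G(F)$ outside the branch locus determines a homomorphism $\Gal(\overline F/F)\to\Delta$ up to conjugacy. Its image is the \emph{Galois group of the fibre}. Over a finite field we obtain in the same way the \emph{Frobenius class} of $x$. We shall use Jordan's theorem that no proper subgroup of a finite group meets all conjugacy classes. Equivalently, a transitive permutation group of degree greater than one contains an element without fixed points.

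By purity, the branch locus of a cover is a divisor, which we take to be reduced. Let $\Din\subset\Delta$ be the normal subgroup generated by the inertia groups of the prime divisors of $W$. A subcover $Y=W/\Delta_1$ is \'etale if and only if $\Din$ acts trivially on $\Delta/\Delta_1$. It has no non-trivial \'etale subcover if and only if $\Din$ acts transitively. In the latter case we call $Y$ a \emph{PB-cover}, after the pull-back condition of \cite{Za10}. A PB-cover is geometrically integral and remains a PB-cover over any larger field.

Over an algebraically closed field of characteristic zero every \'etale cover of $G$ is an isogeny, for a suitable group structure \cite{BS}. If $G$ is commutative, an isogeny of degree $d$ is dominated by the multiplication map $[d]$.

\begin{lemma}\label{pb}
Let $Y\to G$ be a cover of degree $d$ of a commutative group over an algebraically closed field of characteristic zero.
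\begin{enumerate}
\item If $[d]^*Y$ is irreducible, then $Y$ is a PB-cover. If $Y$ is a PB-cover, then so is $[n]^*Y$ for every $n\geq1$.
\item There is an $n$ such that the Galois closure of each component of $[n]^*Y$ is a PB-cover. If $Y$ is ramified, these components have degree greater than one.
\end{enumerate}
\end{lemma}
\begin{proof}
A non-trivial \'etale subcover of $Y$ splits after pull-back by $[d]$. Let $\Delta$ be the monodromy group of $Y$. Pull-back by $[n]$ does not change the inertia groups, which gives the rest of (i). For $n=|\Delta|$ the monodromy group of $[n]^*Y$ is $\Din$. Its orbits all have the same size because it is normal in $\Delta$. This gives (ii).
\end{proof}

\begin{lemma}\label{restrict}
Let $Y\to G$ be a geometrically integral cover. Let $H\subset G$ be a connected closed subgroup such that the branch divisor is not stable under right translation by $H$. For $Q\in G$ let $Y_Q\to H$ be the pull-back of $Y$ along $h\mapsto Qh$. For all $Q$ in a dense open subset of $G$ the following holds.
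\begin{enumerate}
\item $Y_Q$ is normal and each of its geometric components is a ramified cover of $H$.
\item If $H$ is commutative and the geometric monodromy group of $Y$ is primitive, then $Y_Q$ is a PB-cover.
\end{enumerate}
\end{lemma}
\begin{proof}
We work over $\overline k$. The pull-back of $Y$ along the multiplication $m\colon G\times H\to G$ is isomorphic to $Y\times H$. It has the same monodromy group $\Delta$ and the same inertia groups as $Y$. Let $B_0$ be a component of the branch divisor which is not stable under $H$. Then $B_0H$ is dense, so $m^{-1}(B_0)$ dominates the first factor $G$.

Let $\Omega$ be an algebraic closure of the function field of this factor, and let $Y_\Omega\to H_\Omega$ be the geometric generic fibre. It is normal and its components are conjugate. The extension of constants is unramified along $m^{-1}(B_0)$, so every inertia group over $B_0$ is an inertia group of $Y_\Omega\to H_\Omega$. Hence all components are ramified. These inertia groups generate a non-trivial normal subgroup of $\Delta$. If $\Delta$ is primitive this subgroup is transitive, and $Y_\Omega$ is a PB-cover.

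All these properties pass from the geometric generic fibre to the fibres over a dense open set. For the last one we use Lemma \ref{pb}(i).
\end{proof}

The passage to cyclic subgroups uses the $p$-adic argument familiar from the Skolem--Mahler--Lech theorem.

\begin{lemma}\label{cyclic}
Let $S_1,\ldots,S_r$ be proper closed subgroups of $G$. There is a $\gamma\in\Gamma$ such that the closure of $\gamma^\Z$ is connected and is contained in none of the $S_i$.
\end{lemma}
\begin{proof}
Extend $G$ to a smooth group scheme over a finitely generated subring of $k$ over which $\Gamma$ is integral. By \cite{Ca}, for a suitable $p$ there is an embedding $k\subset\Q_p$ taking this ring into $\Z_p$. On a small open subgroup $U$ of the compact group $G(\Z_p)$ the logarithm is defined, and $\gamma\in U$ lies in $S_i$ if and only if $\log\gamma\in\Lie S_i$. The group $\Gamma\cap U$ has finite index in $\Gamma$, so it contains a $\gamma$ outside all $S_i$. As $\log\gamma^n=n\log\gamma$, no $\gamma^n$ with $n\neq0$ lies in any $S_i$. A suitable power of $\gamma$ generates a subgroup with connected closure.
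\end{proof}

The next lemma will reduce the commutative case to number fields. For abelian varieties it is due to N\'eron and Serre.

\begin{lemma}\label{specialize}
Let $G$ be commutative and let $P\in G(k)$ generate a dense subgroup. After a finite extension of $k$, the pair $(G,P)$ extends over a smooth $\Q$-variety $S$ with function field $k$ such that $\Z P_s$ is dense in $G_s$ for a dense set of closed points $s\in S$.
\end{lemma}
\begin{proof}
We may assume that $G$ is an extension over $S$ of an abelian scheme $A$ by the product of a split torus $T$ and a vector group $V$, and that all geometric endomorphisms of the generic fibre of $A$ are defined over $S$. The groups
\[A(k),\qquad A^\vee(k),\qquad \{\chi(P)\mid\chi\in\Hom(G,\Gm)\}\]
are finitely generated, so we may assume that they consist of sections over $S$.

Fix a prime $\ell$. The group $\pi_1(S)$ acts on the $\ell$-power division points of these sections through an $\ell$-adic Lie group. By a theorem of Serre (\cite[\S10.6]{Se97}, \cite[\S1]{No}), there is a dense set of closed points $s$ whose decomposition group surjects onto this Lie group. For such an $s$, Faltings' theorem shows that every geometric endomorphism of $A_s$ has a positive multiple which lifts to $A$. Moreover, specialization is injective on the three groups. Indeed, an element of the kernel has a $k$-rational $\ell^n$-th division point for all $n$. It is therefore torsion, and hence trivial.

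If $\Z P_s$ is not dense, then $P_s$ is killed by a non-zero homomorphism, defined over $\overline\Q$, from $G_s$ to an abelian variety, to $\Gm$ or to $\Ga$. In the first case a non-zero endomorphism of $A_s$ kills the image of $P_s$. By the above, a non-zero endomorphism of $A$ then kills the image of $P$, which is absurd.

A character of $T$ extends to $G_s$ if and only if the associated extension class in $A^\vee(k)$ vanishes at $s$. By injectivity, every character $\chi$ of $G_s$ comes from $G$, and $\chi(P_s)=1$ implies $\chi(P)=1$. This excludes the second case.

Finally, $\Hom(G_s,\Ga)$ is the kernel of the linear map $V_s^\vee\to H^1(A_s,\oo)$ given by the extension. After shrinking $S$ these kernels form a vector bundle, and evaluation at $P$ is injective on each of its fibres. This excludes the third case.
\end{proof}

We record two results that will be needed. The first is the main theorem of Kummer theory, due to Ribet \cite{Ri} and completed by Bertrand \cite{Be88} and Hindry \cite{Hi}. See also \cite[Theorem 5.2]{Be11}.

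\begin{theo}\label{kummer}
Let $J$ be the product of an abelian variety and a torus over a number field $K$. Let $x\in J(K)$, let $J_x$ be the identity component of the closure of $\Z x$, and let $(x_n)$ be a compatible system of points with $nx_n=x$. Then the image of
\[\Gal(\Kb/K(J_\tors))\to\varprojlim J[n],\qquad\kappa\mapsto(\kappa x_n-x_n)_n\]
contains an open subgroup of $\varprojlim J_x[n]$.
\end{theo}

The second is the cyclotomic irreducibility theorem of Dvornicich and Zannier \cite{DZ}, in the form of \cite[Theorem 2.1]{Za10}.

\begin{theo}\label{cyclotomic}
Let $W\to\Gm^r$ be a PB-cover over a number field $K$. Outside a proper closed subset of $\Gm^r$, the fibre over every torsion point is irreducible over $K(\mu_\infty)$.
\end{theo}

\section{Reductions of a point and subtori}\label{sec:tori}

In this section and the next, $K$ is a number field, $G\neq0$ is a connected commutative group over $K$, and $P\in G(K)$ generates a dense subgroup. We write
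\[0\to T\times V\to G\to A\to0\]
with $A$ an abelian variety, $V$ a vector group and $T$ a torus, which we assume to be split. Objects over $K$ are tacitly extended over a ring of $S$-integers. They can then be reduced modulo almost all, that is all but finitely many, primes $\p$. The residue field is $\F_\p$ and its characteristic is $p$.

Although $\Z P$ meets every proper algebraic subgroup trivially, its reductions need not do so.

\begin{defi}\label{accessible}
A connected closed subgroup $H\neq0$ of $G$ is \emph{accessible} if the following holds for every finite extension $K'$ of $K$, every Galois PB-cover $W\to H$ over $K'$ and every element $\delta$ of its group $\Delta$. For infinitely many primes $\p$ of $K'$, some multiple of $P$ reduces to a point of $H(\F_\p)$ which lies outside the branch divisor and whose Frobenius class contains $\delta$.
\end{defi}

We shall produce such primes by Zannier's method of transfer from torsion points \cite{Za10}, in the following form.

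\begin{lemma}\label{transfer}
Let $H$ be a connected closed subgroup of $G$, and let $K'$, $W$ and $\delta$ be as above. Let $N\geq1$, let $\zeta\in H[N^\infty]$ lie outside the branch divisor, and let $\tau\in\Gal(\Kb/K')$. Assume that
\begin{enumerate}
\item $\tau$ fixes $\zeta$ and acts on the fibre over $\zeta$ through a conjugate of $\delta$,
\item the fixed points of $\tau$ in $G[N^\infty]$ are killed by a power $M$ of $N$,
\item $jP-\zeta=My$ for some $j\in\Z$ and some $y\in G(\Kb)$ fixed by $\tau$.
\end{enumerate}
Then there are infinitely many primes $\p$ as in Definition \ref{accessible}.
\end{lemma}
\begin{proof}
Let $L$ be a finite Galois extension of $K'$ over which $y$, the points of $G[MN]$ and the points of the fibre over $\zeta$ are defined. By Chebotarev's theorem, $\tau|_L$ is the Frobenius element of infinitely many primes of $L$. Take such a prime with large residue characteristic, and let $\p$ be the prime of $K'$ below it. Then $y$ and $\zeta$ reduce into $G(\F_\p)$, and the Frobenius class of the reduction of $\zeta$ contains $\delta$.

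By (ii), every point of $G(\F_\p)$ killed by $MN$ is killed by $M$. So $M$ kills the $N$-primary part of $G(\F_\p)$. Choose $n\equiv1\bmod M$ divisible by the part of $|G(\F_\p)|$ that is prime to $N$. Then $nM$ kills $G(\F_\p)$, so $njP=n\zeta+nMy$ has the same reduction as $\zeta$.
\end{proof}

For the rest of this section assume that $T\neq0$, and fix a prime $\ell$. Let $T_\ell G$ be the Tate module and $V_\ell G=T_\ell G\otimes\Q_\ell$, so that $G[\ell^\infty]=V_\ell G/T_\ell G$. Choose points with $P_0=P$ and $\ell P_{n+1}=P_n$. For $\tau\in\Gal(\Kb/K)$ put $c(\tau)=(\tau P_n-P_n)_n\in T_\ell G$. If $\tau-1$ is invertible on $V_\ell G$, define
\[v(\tau)=(\tau-1)^{-1}c(\tau),\qquad\zeta(\tau)=v(\tau)\bmod T_\ell G.\]
Such a $\tau$ has only finitely many fixed points in $G[\ell^\infty]$, and $\zeta(\tau)$ is one of them. It also fixes the points $y_n=P_n-(\ell^{-n}v(\tau)\bmod T_\ell G)$, which satisfy $\ell^ny_n=P-\zeta(\tau)$. Thus conditions (ii) and (iii) of Lemma \ref{transfer} hold, with $N=\ell$, for every multiple of $\zeta(\tau)$.

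Let $\mathcal Z(K')$ be the set of points of $T$ that are multiples of $\zeta(\tau)$ for some such $\tau\in\Gal(\Kb/K')$. The next lemma replaces Kummer theory for $G$. That the Weil pairing governs the orders of deficient points was observed by Bertrand and Edixhoven \cite{BE}.

\begin{lemma}\label{infinite}
The set $\mathcal Z(K')$ is infinite for every finite extension $K'$ of $K$.
\end{lemma}
\begin{proof}
We may take $K'=K$. It suffices to show that the ratio of the order of $\zeta(\tau)$ to the order of its image in $A$ is unbounded. For this we may divide $G$ by $V$ and by a subtorus of codimension one in $T$. So let $G$ be an extension of $A$ by $\Gm$, with class $q\in A^\vee(K)$.

Choose a splitting $V_\ell G=\Q_\ell(1)\oplus V_\ell A$ of vector spaces. The affine maps $v\mapsto\tau v+c(\tau)$ form a compact $\ell$-adic Lie group $\mathcal R$ of matrices
\[\begin{pmatrix}\chi&u&w\\0&r&a\\0&0&1\end{pmatrix},\]
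where $\chi$ is the cyclotomic character and $r$ is the action on $V_\ell A$. The components of $v(\tau)$ are
\begin{equation}\label{components}
v_A=(r-1)^{-1}a,\qquad v_T=(\chi-1)^{-1}(w-uv_A).
\end{equation}
We must show that $|v_T|/\max(1,\|v_A\|)$ is unbounded.

Let $\mathcal K\subset\mathcal R$ be the subgroup where $\chi=1$ and $r=1$. On $\mathcal K$, the entry $a$ is the Kummer map of the image of $P$ in $A$. The entry $u\in\Hom(V_\ell A,\Q_\ell(1))=V_\ell A^\vee$ is, up to sign, the Kummer map of $q$.

Call $\xi\in\Lie\mathcal R$ \emph{regular} if its first two diagonal blocks $x\in\Q_\ell$ and $X\in\operatorname{End}(V_\ell A)$ are invertible. By Bogomolov's theorem \cite{Bo}, the Lie algebra $\mathfrak g$ of $r(\mathcal R)$ contains the scalars. Since $\det r=\chi^{\dim A}$, every invertible $X\in\mathfrak g$ with non-zero trace comes from a regular $\xi$. Regular elements clearly exist for $A=0$ too. For regular $\xi$, for $\kappa\in\mathcal K$ and large $j$ put
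\[\tau_j=\kappa\exp(\ell^j\xi)\in\mathcal R.\]
Then $\|\tau_j-\kappa\|=O(\ell^{-j})$ and
\[\chi(\tau_j)-1=\ell^j(x+o(1)),\qquad r(\tau_j)-1=\ell^j(X+o(1)).\]

Suppose first that $q$ is torsion, which includes the case $A=0$. Then $G$ is isogenous to $\Gm\times A$, and we can choose the splitting so that $u=0$. Theorem \ref{kummer} provides a $\kappa$ with $a(\kappa)=0$ and $w(\kappa)\neq0$. By (\ref{components}), $v_A(\tau_j)$ is bounded while $|v_T(\tau_j)|\to\infty$, as required.

Now suppose that $q$ is not torsion. By (\ref{components}),
\[\|v_A(\tau_j)\|=O(\ell^j),\qquad v_T(\tau_j)=-\ell^{-2j}x^{-1}\bigl(u(\kappa)X^{-1}a(\kappa)+o(1)\bigr).\]
So we are done unless $u(\kappa)X^{-1}a(\kappa)=0$ for all $\kappa$ and all regular $\xi$. Assume this.

The pairs $(a(\kappa),u(\kappa))$ form a lattice in a Galois submodule $E$ of $V_\ell A\oplus V_\ell A^\vee$. Define a bilinear form on $E$ by $b((a,u),(a',u'))=ua'$. By Theorem \ref{kummer}, the $a(\kappa)$ span $V_\ell A$ and some $u(\kappa)$ is non-zero. Hence $b\neq0$. Taking $X=1-tY$ with $Y\in\mathfrak g$ and $t$ small, we find that
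\[b(e,e)=0,\qquad b(e,Ye)=0\qquad(e\in E).\]
Thus $b$ is alternating and $b(e,Ye')=b(Ye,e')$. On the other hand, the Galois group multiplies $b$ by $\chi$, so
\[b(Ye,e')+b(e,Ye')=d\chi(Y)\,b(e,e').\]
Therefore $Y$ acts as the scalar $d\chi(Y)/2$ on the non-zero quotient of $E$ by the radical of $b$. An open subgroup of the Galois group thus acts on this quotient by a square root of $\chi$. This is impossible, because all Hodge--Tate weights of $V_\ell(A\times A^\vee)$ are integers.
\end{proof}

\begin{prop}\label{torus}
If $T\neq0$, then $T$ contains an accessible subtorus.
\end{prop}
\begin{proof}
The closures of the sets $\mathcal Z(K')$ decrease as $K'$ grows, so there is a smallest one. It is a finite union of torsion translates of subtori \cite{La}, and by Lemma \ref{infinite} it has a component $\zeta_0+H$ with $H\neq0$. The sets $\mathcal Z(K')$ are stable under multiplication by integers. Multiplying by the order of $\zeta_0$, we see that $\mathcal Z(K')\cap H$ is dense in $H$ for every $K'$.

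Let $K'$, $W$, $\Delta$ and $\delta$ be as in Definition \ref{accessible}. Put $K_\infty=K'(\mu_{\ell^\infty})$, and let $L\supset K_\infty$ be the field generated over $K'$ by $G[\ell^\infty]$ and the points $P_n$. The compact $\ell$-adic Lie group $\Gal(L/K_\infty)$ is topologically finitely generated. So $L/K_\infty$ has only finitely many subextensions of degree at most $|\Delta|$. They all lie in $K''(\mu_\infty)$ for some number field $K''\supset K'$.

By Theorem \ref{cyclotomic} there is a $\zeta\in\mathcal Z(K')\cap H$, outside the branch divisor, whose fibre is irreducible over $K''(\mu_\infty)$. Let $F$ be the splitting field of this fibre over $K_\infty$. Then $\Gal(F/K_\infty)=\Delta$ and $F\cap K''(\mu_\infty)=K_\infty$. By the choice of $K''$ we get $F\cap L=K_\infty$, so $\Gal(\Kb/L)$ surjects onto $\Delta$.

Choose $\tau\in\Gal(\Kb/K')$ such that $\zeta$ is a multiple of $\zeta(\tau)$. Multiplying $\tau$ by an element of $\Gal(\Kb/L)$ does not change $\zeta(\tau)$, so we can arrange that $\tau$ acts on the fibre through $\delta$. Now Lemma \ref{transfer} applies.
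\end{proof}

\section{Vector extensions in positive characteristic}\label{sec:vector}

We now assume that $T=0$ and $A\neq0$. Choose a simple abelian subvariety $A_0\neq0$ of $A_{\Kb}$, and a connected subgroup $H\subset G_{\Kb}$ of minimal dimension with image $A_0$. After enlarging $K$ we have an exact sequence
\[0\to V_0\to H\xrightarrow{\ \rho\ }A_0\to0\]
over $K$, with $V_0$ a vector group. By construction, every proper connected subgroup of $H_{\Kb}$ lies in $V_0$. Our aim is to show that $H$ is accessible.

Put $g=\dim A_0$ and $h=\dim H$. A subscript $\p$ denotes the geometric special fibre. We regard elements of Lie algebras as invariant derivations. Call a prime $\p$ of good reduction \emph{admissible} if $A_{0,\p}$ has positive $p$-rank, and put
\[X=[p]H_\p.\]
The use of this subgroup is analogous to Raynaud's in \cite{Ra}, and the trace argument in the next proof is as in \cite{Og}.

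\begin{lemma}\label{admissible}
There are infinitely many admissible primes. For such a prime, $X$ is an abelian variety, $\rho\colon X\to A_{0,\p}$ is an isogeny, and $\Lie X\not\subset\Lie V_{0,\p}$.
\end{lemma}
\begin{proof}
Let $\ell>2g$ be a prime. If $\p$ has degree one and splits in $K(A_0[\ell])$, then the trace of Frobenius is congruent to $2g$ modulo $\ell$, and so it is non-zero. Its absolute value is at most $2g\sqrt p$. For large $p$ it is therefore prime to $p$, and the $p$-rank is positive.

Since $[p]$ kills $V_{0,\p}$, we have $[p]=\varphi\circ\rho$ for a surjective homomorphism $\varphi\colon A_{0,\p}\to X$. As $\rho\circ\varphi=[p]$, both $\varphi$ and $\rho|_X$ are isogenies. The differential of $\varphi$ is zero, because that of $[p]$ is zero and $\rho\colon H_\p\to A_{0,\p}$ is smooth. An isogeny with zero differential has inseparable degree at least $p^g$. If $\Lie X\subset\Lie V_{0,\p}$, this applies to $\rho|_X$ as well. Then $[p]$ is purely inseparable on $A_{0,\p}$, contrary to admissibility.
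\end{proof}

Fix an ample divisor $\Theta$ on $A_0$. If $\lambda\colon X'\to A_{0,\p}$ is an isogeny and $D$ is a divisor on $X'$, we put
\[\deg D=\frac{D\cdot(\lambda^*\Theta)^{g-1}}{\deg\lambda}.\]
This is positive for non-zero effective $D$ and is invariant under pull-back by isogenies. On $A_0$ itself we put $\deg D=D\cdot\Theta^{g-1}$.

\begin{lemma}\label{zero}
Let $f_1,\ldots,f_s$ be linearly independent regular functions on an open subset $U\subset H$. There is an integer $\mu$ such that the following holds for almost all $\p$. If $f$ is a non-trivial $\overline\F_\p$-linear combination of the $f_i$, if $x\in U(\overline\F_\p)$ and if $\partial\in\Lie H_\p\smallsetminus\Lie V_{0,\p}$, then $\partial^jf(x)\neq0$ for some $0\leq j\leq\mu$.
\end{lemma}
\begin{proof}
The equations $f(x)=\cdots=\partial^\mu f(x)=0$ define a decreasing chain of closed subsets of $\mathbb P^{s-1}\times U\times(\Lie H\smallsetminus\Lie V_0)$. It suffices to show that one of them is empty in characteristic zero. Otherwise, by Noetherianity, some $\Kb$-point $(f,x,\partial)$ lies in all of them. Then $f$ vanishes on the formal arc $x+\exp(t\partial)$. The closure of this arc is a translate of the smallest algebraic subgroup whose Lie algebra contains $\partial$. That subgroup is connected and does not lie in $V_0$, so it is $H$. Hence $f=0$, a contradiction.
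\end{proof}

Let $D$ be an effective divisor on $H$. We can apply the lemma to finitely many local equations of $D$, with $\partial\in\Lie X$. It shows that for almost all admissible $\p$ \emph{no translate of $X$ is contained in $D_\p$, and the multiplicities of the components of $D|_X$ are bounded independently of $\p$}.

The next lemma says that $X$ is rarely tangent to a fixed divisor. It is an analogue of Yamanoi's truncation results for entire curves \cite{Ya}.

\begin{lemma}\label{tangent}
Let $B$ be a reduced effective divisor on $H$ and let $\varepsilon>0$. For almost all admissible $\p$, the multiple components of $B|_X$, counted with their multiplicities, have total degree at most $\varepsilon$.
\end{lemma}
\begin{proof}
As the multiplicities are bounded, it suffices to make $\sum\deg E$ small, where $E$ runs through the multiple components. Finitely many affine sets $U=\rho^{-1}(A_0\smallsetminus\Theta')$, with $\Theta'$ ample and effective, cover $H$. We fix one of them and consider only those $E$ that meet $U_\p$.

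Choose generators $u_1,\ldots,u_s$ of $\oo(U)$ such that $u_1,\ldots,u_h$ are algebraically independent. Choose $c$ such that $\dv(u_i)\geq-c\rho^*\Theta'$, and such that invariant derivations take each $u_i$ to a polynomial of degree at most $c$ in $u_1,\ldots,u_s$.

Let $\partial_1,\ldots,\partial_g$ be a basis of $\Lie X$ with $\partial_1\notin\Lie V_{0,\p}$. Let $Z\subset U_\p$ be the closed set given locally by $f=\partial_1f=0$, where $f$ is an equation of $B$. It contains all the sets $E\cap U_\p$. It contains no component of $B_\p\cap U_\p$. Indeed, $B_\p$ is reduced, so at the generic point of such a component we would have $\partial_1f\in(f)$, and all $\partial_1^jf$ would vanish there, contrary to Lemma \ref{zero}. Thus $\dim Z\leq h-2$. Moreover, $Z$ is cut out in $\mathbb A^s$ by equations of bounded degree. By B\'ezout's theorem and the usual bound for Hilbert functions, the polynomials of degree at most $t\geq1$ induce on $Z$ a space of functions of dimension at most $c't^{h-2}$, where $c'$ does not depend on $\p$.

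Fix an integer $L\geq1$. We look for a non-zero polynomial $\theta$ of degree at most $n$ in $u_1,\ldots,u_h$ such that
\[\partial_i^j\theta|_Z=0\qquad(1\leq i\leq g,\ 0\leq j<Ln).\]
These are at most $gLn\,c'(n+cLn)^{h-2}=O(n^{h-1})$ linear conditions on $\binom{n+h}{h}$ coefficients. So we can fix an $n$, independent of $\p$, for which $\theta$ exists. By Lemma \ref{zero}, applied to the monomials of degree at most $n$ in $u_1,\ldots,u_h$, we have $\theta|_X\neq0$ for almost all admissible $\p$.

Let $t$ be a uniformizer of $X$ along $E$. Since $E$ is generically smooth, some $\partial_it$ is a unit along $E$. If $\theta|_X$ has order $j<p$ along $E$, then $\partial_i^j\theta$ does not vanish on $E$. For $p>Ln$ the order is therefore at least $Ln$. As $\dv(\theta|_X)+cn\,\rho^*\Theta'|_X$ is effective, we obtain
\[Ln\sum\deg E\leq cn\deg\Theta'.\]
Since $L$ is arbitrary, the lemma follows.
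\end{proof}

In the opposite direction, the following lemma will force any lift of $X$ to meet the ramification locus often. The point is that the section $w$ has no poles on the unramified sheets above the branch divisor.

\begin{lemma}\label{wronskian}
Let $\pi\colon Y\to H$ be a ramified cover such that $K(A_0)$ is algebraically closed in $K(Y)$. There are a line bundle $\mathcal L$ of positive degree on $A_0$ and a non-zero rational section $w$ of $(\rho\pi)^*\mathcal L^{-1}$ which is regular wherever $\pi$ is \'etale.
\end{lemma}
\begin{proof}
Let $Y^\circ\subset Y$ be the \'etale locus and $r=\dim V_0$. The hypothesis implies $r\geq1$. The trace form identifies $\mathcal M=(\pi_*\oo_Y)^\vee$ with the inverse different. So the local sections of $\mathcal M$ are rational functions on $Y$ without poles on $Y^\circ$. Moreover, $2c_1(\mathcal M)$ is the class of the discriminant divisor $D>0$.

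As $H$ is an affine bundle over $A_0$, the divisor $D$ is linearly equivalent to $\rho^*D_0$ for some divisor $D_0$ on $A_0$. Choose a large admissible prime and a point $x\in D_\p$. Then $D_\p$ cuts out a non-zero effective divisor on $x+X$. Hence $\deg D_0>0$.

The torsor $H$ is the complement of a hyperplane subbundle $H_\infty$ in a projective bundle $\overline\rho\colon\overline H\to A_0$, which is associated with an extension of trivial vector bundles. So the class $\xi$ of $H_\infty$ satisfies $\xi^{r+1}=0$, and the relative tangent bundle has first Chern class $(r+1)\xi$. Extend $\mathcal M$ to a torsion free coherent sheaf $\overline{\mathcal M}$ on $\overline H$. Then $2c_1(\overline{\mathcal M})-\overline\rho^*D_0$ is a multiple of $\xi$. Put
\[\mathcal E_n=\overline\rho_*\bigl(\overline{\mathcal M}(nH_\infty)\bigr)\subset\rho_*\mathcal M.\]
For large $n$ the higher direct images vanish, and the Grothendieck--Riemann--Roch theorem gives
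\[\deg c_1(\mathcal E_n)=\frac{n^r}{2\,r!}\deg D_0+O(n^{r-1}).\]
Fix $n$ such that $\mathcal L=\det\mathcal E_n$ has positive degree.

Let $y_1,\ldots,y_e\in K(Y)$ be a basis over $K(A_0)$ of the generic fibre of $\mathcal E_n$. The elements of $\Lie V_0$ extend to commuting derivations of $K(Y)$, and by hypothesis their field of constants is $K(A_0)$. By the Wronskian criterion there are monomials $\mathcal D_1,\ldots,\mathcal D_e$ in these derivations with $\det(\mathcal D_iy_j)\neq0$. The $\mathcal D_i$ are $\oo_{A_0}$-linear and preserve regularity on $Y^\circ$. So this determinant defines a non-zero $\oo_{A_0}$-linear map $\bigwedge^e\mathcal E_n\to(\rho\pi)_*\oo_{Y^\circ}$. Above the locus where $\mathcal E_n$ is locally free, this is a section of $(\rho\pi)^*\mathcal L^{-1}$ on $Y^\circ$. The complement has codimension at least two, so the section extends to all of $Y^\circ$.
\end{proof}

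\begin{prop}\label{irreducible}
Let $W\to H$ be a Galois PB-cover with group $\Delta$ and branch divisor $B$. For almost all admissible $\p$ and every isogeny $\psi\colon X'\to X$, the pull-back of $W_\p$ to the non-empty open set $\psi^{-1}(X\smallsetminus B_\p)$ is connected.
\end{prop}
\begin{proof}
A purely inseparable isogeny is a universal homeomorphism, so we may assume that $\psi$ is \'etale. If the pull-back is disconnected, its monodromy group is a proper subgroup $\Delta_1$ of $\Delta$. Let $\pi\colon Y=W/\Delta_1\to H$ be the corresponding PB-cover. Then $\psi$ lifts to a rational map $s$ from $X'$ to $Y_\p$, which is a morphism because $\pi$ is finite and $X'$ is normal. There are only finitely many $\Delta_1$, so it suffices to fix $Y$ and to exclude such a lift for almost all admissible $\p$.

Let $Z$ be the normalization of $A_0$ in $K(Y)$. Suppose first that $Z\neq A_0$. Then $Z\to A_0$ is ramified, because $Y$ is a PB-cover. For almost all $\p$, the reduction $Z_\p\to A_{0,\p}$ is a separable ramified cover. The lift $s$ embeds the function field of $Z_\p$ into that of $X'$. By separability it lands in the function field of the \'etale part of the isogeny $X'\to A_{0,\p}$. So $Z_\p\to A_{0,\p}$ is \'etale, a contradiction.

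Now suppose that $Z=A_0$, and take $\mathcal L$ and $w$ from Lemma \ref{wronskian}. Choose $c$ such that $f^cw$ is regular for every local equation $f$ of $B$. The zeros and poles of $w$ lie above a fixed divisor of $H$, which does not contain $X$ for almost all admissible $\p$. So $s^*w$ is a non-zero rational section, and its divisor has degree $-\deg\mathcal L$.

Let $E$ be a prime divisor along which $s^*w$ has a pole. Then $\pi$ is not \'etale at any point $y\in s(E)$. We claim that $f\in\mathfrak m_y^2$ at every such closed point. This is clear if $B_\p$ is singular at $\pi(y)$. Otherwise, for $p>|\Delta|$, Abhyankar's lemma shows that the cover is given \'etale locally at $y$ by $t^e=f$, and necessarily $e\geq2$. This proves the claim. Hence $E$ is a multiple component of $\psi^*(B|_X)$, and the order of the pole is at most $c$ times its multiplicity.

Since $\psi$ is \'etale, Lemma \ref{tangent} bounds the degree of the polar divisor of $s^*w$ by $c\varepsilon$. Thus $\deg\mathcal L\leq c\varepsilon$, which is false for small $\varepsilon$.
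\end{proof}

\begin{prop}\label{vector}
The subgroup $H$ is accessible.
\end{prop}
\begin{proof}
Let $K'$, $W$, $\Delta$ and $\delta$ be as in Definition \ref{accessible}. We may take $K'=K$. Since $T=0$, the projection $G\to A$ is an isomorphism on torsion points. By Theorem \ref{kummer} there is an $m_0\geq1$ with the following property: if $Mb=P$ and $t\in G[M]$, then $\kappa b-b=m_0t$ for some $\kappa\in\Gal(\Kb/K(G_\tors))$. Put $m=m_0|\Delta|$ and choose $P'\in G(\Kb)$ with $mP'=P$.

Fix a large admissible prime $\p$ to which Proposition \ref{irreducible} applies, and a place of $\Kb$ above it. Let $\sigma_0$ be a positive power of a Frobenius element at this place such that $\sigma_0$ fixes $P'$. It induces the Frobenius automorphism over some finite field $\F_q\supset\F_\p$. Let $p^c$ kill the $p$-primary part of $X(\F_q)$. Frobenius acts on the $p$-primary torsion of $X(\overline\F_\p)$ through a group $\operatorname{GL}_f(\Z_p)$, which has an open pro-$p$ subgroup. Therefore $X(\F_{q^i})$ has the same $p$-primary part as $X(\F_q)$ for every large prime $i$.

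Apply Proposition \ref{irreducible} to $\psi=[mp^c]$. By the Chebotarev theorem over finite fields, for a large prime $i$ there is a $z\in X(\F_{q^i})$ such that $mp^cz$ lies outside the branch divisor and its Frobenius class over $\F_{q^i}$ contains $\delta$. The order $N$ of $p^cz$ is prime to $p$. So $p^cz$ lifts to a point $\zeta'\in H[N]$, which is fixed by $\sigma=\sigma_0^i$. Put $\zeta=m\zeta'$. Then $\sigma$ satisfies condition (i) of Lemma \ref{transfer}. It satisfies (ii) for some $M$, because its fixed points in $G[N^\infty]$ inject into $G(\F_{q^i})$.

It remains to correct $\sigma$ so that (iii) holds. Choose $b'$ and $\eta$ with $Mb'=P'$ and $M\eta=\zeta'$, and put $y=m(b'-\eta)$. Then $My=P-\zeta$. Since $\sigma$ fixes $P'$ and $\zeta'$, we have $\sigma^{-1}y-y=mt$ for some $t\in G[M]$. Choose $\kappa$ as above for $b=mb'$. Then $\kappa^{|\Delta|}$ fixes $G_\tors$ and every point of the fibre over $\zeta$, and
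\[\kappa^{|\Delta|}y=y+mt=\sigma^{-1}y.\]
So $\tau=\sigma\kappa^{|\Delta|}$ satisfies all three conditions of Lemma \ref{transfer}.
\end{proof}

\section{Cyclic subgroups and main results}\label{sec:main}

We return to a finitely generated field $k$ of characteristic zero and first treat cyclic groups.

\begin{prop}\label{progression}
Let $G$ be a connected commutative group over $k$, let $P\in G(k)$ generate a dense subgroup, and let $\pi_i\colon Y_i\to G$ be finitely many ramified covers. There is a progression of integers $n$ for which $nP$ lies in none of the sets $\pi_i(Y_i(k))$.
\end{prop}
\begin{proof}
Passing to a progression $a+b\Z$ amounts to translating the covers by $-aP$ and replacing $P$ by $bP$. So the covers can be treated one at a time. Let $\pi\colon Y\to G$ be a geometrically integral ramified cover.

Take $S$ as in Lemma \ref{specialize}. After shrinking $S$, the map $\pi$ extends to a finite morphism over $S$ whose fibres are ramified covers. As $S$ is normal, a $k$-point of $Y$ above $nP$ extends to a section. It then gives a rational point of $Y_s$ above $nP_s$. So we may assume that $k=K$ is a number field.

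We use induction on $\dim G$. The trivial group has no ramified covers. Pull $Y$ back by the multiplication map of Lemma \ref{pb}(ii), replace $P$ by a corresponding division point and enlarge $K$. This reduces us to finitely many PB-covers of degree greater than one. We replace each by a geometrically minimal non-trivial subcover. Thus we may assume that $Y$ is a PB-cover of degree $d>1$ with primitive geometric monodromy group.

After enlarging $K$ there is an accessible subgroup $H$. This follows from Propositions \ref{torus} and \ref{vector} unless $G$ is a vector group. In that case $G=\Ga$, because $\Z P$ is dense. Then $P$ generates $G(\F_\p)$ for almost all primes of degree one, and $G$ itself is accessible by the Chebotarev theorem over finite fields.

Suppose first that the branch divisor of $Y$ is stable under $H$. Then $Y$ is \'etale over the generic coset of $H$, so $Y'=[d!]^*Y$ splits completely over the geometric generic coset. Hence the normalization $Z$ of $G/H$ in the function field of $Y'$ has degree $d$ over $G/H$. It is ramified, because $Y'$ is a PB-cover. Enlarge $K$ so that $P=d!P'$ with $P'\in G(K)$. By induction there is a progression of $n$ for which the image of $nP'$ in $G/H$ does not lift to $Z(K)$. For these $n$ the point $nP'$ does not lift to $Y'(K)$, and so $nP$ does not lift to $Y(K)$.

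Suppose now that the branch divisor is not stable under $H$. By Lemma \ref{restrict}(ii) there is a $Q\in\Z P$ such that $Y_Q\to H$ is a PB-cover. By Lemma \ref{pb} there is an $m$ such that $[m]^*Y_Q$ is irreducible and its Galois closure $W$, over a suitable finite extension $K'$, is a PB-cover. Let $\delta$ be an element of its group which fixes none of the $d$ sheets. Since $H$ is accessible, there are a prime $\p$ of $K'$, of good reduction for all these data, and an integer $j$ such that $jP$ reduces to a point of $H(\F_\p)$ whose Frobenius class contains $\delta$. Then $Y$ has no $\F_\p$-point above the reduction of $Q+mjP$. As $\pi$ is finite, no multiple of $P$ with this reduction lies in $\pi(Y(K'))$. These multiples form a progression.
\end{proof}

We can now treat an arbitrary group.

\begin{theo}\label{main}
Let $G$ be a connected algebraic group over a finitely generated field $k$ of characteristic zero, and let $\Gamma\subset G(k)$ be a finitely generated dense subgroup. Let $W\to G$ be a Galois cover with group $\Delta$, \'etale over a dense open subset $U\subset G$. Then $\Gamma$ contains a coset $C\subset U(k)$ of finite index such that the Galois group of the fibre over every point of $C$ contains $\Din$.
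\end{theo}
\begin{proof}
Regard $W$ as a variety over its field of constants. After a finite extension of that field, the \'etale cover $G'=W/\Din$ of $G$ is an isogeny. The preimage $\Gamma'$ of $\Gamma$ in $G'(\overline k)$ is finitely generated and dense, and it is rational over a further finite extension. Cosets of finite index in $\Gamma'$ map onto cosets of finite index in $\Gamma$. Replacing $(G,\Gamma)$ by $(G',\Gamma')$, we may therefore assume that $\Delta=\Din$. We may also assume that the geometric components of the branch divisor are defined over $k$.

We first find one point whose fibre has Galois group $\Delta$. For every proper subgroup $\Delta_1\subset\Delta$ the cover $W/\Delta_1$ is ramified. The stabilizers of the components of the branch divisor under right translation are proper closed subgroups of $G$. By Lemma \ref{cyclic} there is a $\gamma\in\Gamma$ such that the closure $H$ of $\gamma^\Z$ is connected and stabilizes none of these components. By Lemma \ref{restrict}(i) there is a $Q\in\Gamma\cap U$ such that each $(W/\Delta_1)_Q$ is a disjoint union of ramified covers of the commutative group $H$. By Proposition \ref{progression}, for all $n$ in some progression the point $Q\gamma^n$ lifts to none of the $W/\Delta_1$. These points are dense in $QH$, so one of them, say $x$, lies in $U$. The fibre over $x$ has Galois group $\Delta$.

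Let $R\subset k$ be a normal finitely generated subring with fraction field $k$ over which $G$, $U$ and the $\Delta$-torsor $W|_U$ are defined, with $\Gamma\subset G(R)$ and $x\in U(R)$. The fibre over $x$ is a connected $\Delta$-torsor over $\operatorname{Spec}R$. By the Chebotarev theorem for schemes of finite type over $\Z$ \cite[Chapter 9]{Se12}, each conjugacy class of $\Delta$ is the Frobenius class of the reduction of $x$ at some maximal ideal of $R$. Choose one such ideal for each class. Let $C$ be the set of elements of $\Gamma$ congruent to $x$ modulo all of them. This is a coset of finite index. Every point of $C$ lies in $U(k)$, and the Galois group of its fibre meets every conjugacy class of $\Delta$. By Jordan's theorem it equals $\Delta$.
\end{proof}

\begin{cor}\label{problems}
Problems WH and HI have affirmative answers for every $k$, $G$ and $\Gamma$. The coset can be chosen inside any given dense open subset of $G$.
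\end{cor}
\begin{proof}
Apply Theorem \ref{main} to a Galois cover $W$ that dominates all the $Y_i$, and write $Y_i=W/\Delta_i$. The orbits of the normal subgroup $\Din$ on $\Delta/\Delta_i$ all have the same size. If $Y_i$ is ramified this size is greater than one, so the fibres over $C$ have no rational point. If $Y_i$ is a PB-cover there is only one orbit, so these fibres are integral.
\end{proof}

A subset of $G(k)$ is called \emph{strongly thin} if, outside a proper closed subset, it is contained in the union of the sets $\pi_i(Y_i(k))$ for finitely many ramified covers. The following corollary settles the question from \cite{Lu} recalled in the introduction.

\begin{cor}\label{integral}
No dense subgroup of $G(k)$ is strongly thin. In particular, let $R$ be a normal finitely generated domain of characteristic zero and $\mathcal G$ a group scheme of finite type over $R$ with connected generic fibre. If $\mathcal G(R)$ is dense in the generic fibre, then it is not strongly thin.
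\end{cor}
\begin{proof}
By Corollary \ref{problems} it suffices to show that a dense subgroup $\Omega\subset G(k)$ contains a finitely generated dense subgroup. Choose a finitely generated subgroup whose closure has maximal dimension, and let $H$ be the identity component of this closure. Adding finitely many generators does not change $H$. Hence $H$ is normalized by $\Omega$, and so by $G$, and the image of $\Omega$ in $(G/H)(k)$ is locally finite. The finite subgroups of $(G/H)(k)$ have bounded order, by the Mordell--Weil theorem for the abelian quotient and Schur's bound for the linear part. So the image of $\Omega$ is finite. It is also dense, and therefore $H=G$.
\end{proof}

We also obtain a version of Pisot's $d$-th root conjecture for all algebraic groups. For linear recurrences the conjecture was proved in \cite{Za00}.

\begin{cor}\label{root}
Let $f\in k(G)^\times$ and $d\geq2$. If $\dv(f)$ is not divisible by $d$, then $\Gamma$ contains a coset of finite index on which $f$ is defined and takes no value that is a $d$-th power in $k$.
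\end{cor}
\begin{proof}
The normalization of $G$ in each factor of $k(G)[t]/(t^d-f)$ is ramified. Apply Corollary \ref{problems} to these covers and to the open set on which $f$ is a unit.
\end{proof}

The smallest groups for which these results are new have dimension two.

\begin{ex}\label{ex}
Let $E$ be an elliptic curve over $k$. Let $G$ be either the non-split extension of $E$ by $\Ga$, or an extension of $E$ by $\Gm$ whose class has infinite order. A one-dimensional subgroup mapping onto $E$ would split the extension up to isogeny, so the linear part is the only connected subgroup of dimension one. Hence any $P\in G(k)$ whose image in $E$ has infinite order generates a dense subgroup. This subgroup meets each fibre of $G\to E$ at most once, so Hilbert irreducibility along the fibres gives no information. By Proposition \ref{progression}, for every ramified cover of $G$ there is nevertheless a progression of multiples of $P$ that do not lift.
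\end{ex}

\end{document}
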